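\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\lct}{\operatorname{lct}}
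\newcommand{\edim}{\operatorname{edim}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}

\title[Singularities in the K\"ahler minimal model program]{Boundedness of the singularities created by K\"ahler flips and contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound, in every dimension, the singularities that a step of the minimal model program can create. The target of a Mori contraction of a compact K\"ahler $n$-manifold has multiplicity and embedding dimension bounded in terms of $n$ alone. After any $k$ flips and divisorial contractions, the local volumes are bounded below and the Cartier indices are bounded above in terms of $n$ and $k$ alone. No bigness, polarization or scaling is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

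The minimal model program (MMP) began with Mori's classification of the extremal contractions of a smooth projective $3$-fold \cite{Mor82}. That classification shows that singularities cannot be avoided, and also that those which appear at the first step belong to a short list. In higher dimensions flips exist by \cite{BCHM10}, but the proof says little about their singularities beyond an inequality of discrepancies.

For compact K\"ahler $3$-folds the program was carried out by H\"oring and Peternell \cite{HP16}, and for dlt pairs by Das and Hacon \cite{DH20}. Hacon and Xie have since constructed the contractions in all dimensions \cite{HX26}, and the MMP with scaling is now known to terminate \cite{HW26,HL26}. Termination of arbitrary sequences of flips is known for $4$-folds \cite{OAI26} and is open in general. The main obstacle is to control how bad the singularities become. In this article we give such a control for each step, with constants that do not depend on the global geometry of the variety.

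\begin{theorem}\label{t-one}
For every $n$ there is an integer $N=N(n)$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ and $f:X\to Z$ a contraction such that $-K_X$ is $f$-ample.
\begin{enumerate}
\item Every point of $Z$ has embedding dimension and multiplicity at most $N$.
\item Let $X\dashrightarrow X'$ be any finite sequence of $K_X$-flips and divisorial contractions over $Z$. Then at every point of $X'$ the local volume is at least $1/N$, and every $\Q$-Cartier divisorial sheaf has index at most $N$.
\end{enumerate}
If $X$ and $Z$ are projective and $n\geq 2$, the indices in (2) are at most $n^{3n}$.
\end{theorem}

This applies to every extremal contraction of $X$, whether small, divisorial or of fiber type. It also applies to the morphism attached to a nef class $K_X+\omega$, with $\omega$ K\"ahler, by the base point free theorems of \cite{DH20,HX26}. For extremal contractions of projective $3$-folds the result is contained in \cite{Mor82}. For small contractions of projective $4$-folds it is contained in \cite{Kaw89}, and further contractions with fibers of dimension two are described in \cite{AW98}. Birkar has bounded the log discrepancies of the base of a Fano fibration from below \cite{Bir23}; such a bound does not control the multiplicity.

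To go beyond one contraction we need an invariant that also makes sense for singular pairs.

\begin{definition}\label{d-nu}
Let $(X,B)$ be a klt pair of dimension $n$ and $\Sigma\subset X$ a non-empty compact set. For $t>0$, let $\ell_\Sigma(t)$ be the least value of $\dim_\C\OO_{X,x}/\fa$, where $x\in\Sigma$ and $\fa$ is an $\fm_x$-primary ideal with $\lct_x(X,B;\fa)\leq 1/t$. We set
\[
\nu(X,B;\Sigma):=\liminf_{t\to\infty}\frac{n!\,\ell_\Sigma(t)}{t^n},
\]
and we omit $\Sigma$ when $\Sigma=X$.
\end{definition}

This is a uniform variant of the normalized colength of Blum and Liu \cite{BL21}. It is positive, it equals $n^n$ on a manifold, and it is a lower bound for the local volume of \cite{Li18} at each point of $\Sigma$.

\begin{theorem}\label{t-many}
Fix positive integers $n,q,k$ and a real number $\epsilon>0$. There is a number $\delta=\delta(n,q,k,\epsilon)>0$ with the following property. Let $(X,B)$ be a compact K\"ahler klt pair of dimension $n$ such that $qB$ is integral and $\nu(X,B)\geq\epsilon$. If
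\[
(X,B)\dashrightarrow (X_1,B_1)\dashrightarrow\cdots\dashrightarrow (X_k,B_k)
\]
is any sequence of $(K_X+B)$-flips and divisorial contractions, then $\nu(X_k,B_k)\geq\delta$, and every $\Q$-Cartier divisorial sheaf on $X_k$ has index at most $n^n/\delta$ at every point. If $X_k$ is projective, its embedding dimensions and multiplicities are also bounded in terms of $n,q,k,\epsilon$.
\end{theorem}

For a manifold without boundary, the bounds depend only on $n$ and $k$. Explicit bounds on the Cartier indices along the MMP of a projective $3$-fold are given in \cite{CZ14,HLZ25}. In arbitrary dimension, Han, Qi and Zhuang bound the local volumes along a general type MMP \cite{HQZ25}, and Hacon and Wang bound the index of the adjoint divisor along an MMP with scaling \cite{HW26}. These two bounds are independent of the number of steps, but they depend on the initial pair.

Both theorems come from the following inequality, which is the key result of the article.

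\begin{theorem}\label{t-key}
Let $(X,B)$ and $(X',B')$ be klt pairs of dimension $n$, with proper morphisms $f:X\to Z$ and $f':X'\to Z$, which are bimeromorphic over $Z$. Assume that
\begin{enumerate}[label=(\roman*)]
\item $\OO_X(-m(K_X+B))$ is an $f$-ample and $f$-generated line bundle, where $m$ is a positive integer, and
\item $p^*(K_X+B)\geq p'^*(K_{X'}+B')$ on a common resolution $p:Y\to X$, $p':Y\to X'$.
\end{enumerate}
Then for every non-empty compact set $T\subset f(X)$,
\[
\nu\bigl(X',B';f'^{-1}(T)\bigr)\ \geq\ \frac{\nu\bigl(X,B;f^{-1}(T)\bigr)}{(mn+1)^n}.
\]
\end{theorem}

The comparison of two models through the vanishing orders of a common space of sections follows \cite{HQZ25}. Filtrations of the relative anticanonical ring also underlie the weighted volume of Sun and Zhang \cite{SZ24}. The point here is that effective base point freeness makes this ring generate enough jets along the fibers, so that no polarization of $Z$ is needed.

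To apply Theorem \ref{t-key} again at the next step, we must recover a bound on the Cartier index.

\begin{theorem}\label{t-cover}
Let $x\in(X,B)$ be an analytic klt germ of dimension $n$. Let $(W,w)\to(X,x)$ be a finite Galois morphism from a normal germ, \'etale in codimension one, with group $G$. Then
\[
|G|\cdot\nu(X,B;\{x\})\leq n^n.
\]
\end{theorem}

For algebraic germs this is a consequence of the finite degree formula of Xu and Zhuang \cite{XZ21}. The singularities of a K\"ahler variety need not be algebraic, so we give a direct proof. It adapts their convexity argument, with a fixed point theorem in place of the existence and uniqueness of a minimizing valuation.

The statement that one would ultimately like is the following.

\begin{conjecture}\label{c-uniform}
Along any sequence of flips of a compact K\"ahler klt pair, the numbers $\nu(X_i,B_i)$ are bounded away from zero.
\end{conjecture}

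For projective pairs this would imply termination of flips, by Shokurov's argument \cite{Sho04} and the lower semicontinuity of minimal log discrepancies \cite{Lan26}. We do not prove Conjecture \ref{c-uniform}, and we do not prove termination: the constant in Theorem \ref{t-many} tends to zero as $k$ grows.

The plan of the article is as follows. Section 2 fixes notation and proves a few lemmas on thresholds and jets. Theorem \ref{t-key} is proved in Section 3 and Theorem \ref{t-cover} in Section 4. Section 5 treats the target of a contraction, first in the algebraic case and then in the analytic case. Theorems \ref{t-one} and \ref{t-many} are deduced in Section 6.

\section{Preliminaries}

Varieties are reduced and irreducible complex spaces, unless they are said to be algebraic. In a pair $(X,B)$, the variety $X$ is normal, $B\geq0$ is a $\Q$-divisor, and $K_X+B$ is $\Q$-Cartier. When $mB$ is integral, $\OO_X(m(K_X+B))$ denotes the reflexive hull of $\omega_X^{\otimes m}\otimes\OO_X(mB)$. A divisorial sheaf is a reflexive sheaf of rank one. For singularities of pairs we follow \cite{KM98}. Resolutions are taken over a neighborhood of the compact set under consideration.

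\begin{definition}
Let $(X,B)$ be a klt pair of dimension $n$ and $x\in X$.
\begin{enumerate}[label=(\roman*)]
\item A \emph{contraction} is a proper morphism $f:X\to Z$ onto a normal variety with $f_*\OO_X=\OO_Z$.
\item A \emph{divisorial valuation} is $v=c\cdot\operatorname{ord}_E$, where $c\in\Q_{>0}$ and $E$ is a prime divisor on a resolution of an open subset of $X$. Its center is the image of $E$, and its log discrepancy is $A_{X,B}(v)=c(1+a(E,X,B))$.
\item For non-zero ideals $\fa_i\subset\OO_{X,x}$ and rational numbers $c_i\geq0$, we say that $\prod\fa_i^{c_i}$ is \emph{klt at $x$} if $\sum c_iv(\fa_i)<A_{X,B}(v)$ for every divisorial valuation $v$ whose center contains $x$. We write $\lct_x(\fa)$ for the supremum of the $c$ such that $\fa^c$ is klt at $x$. For a proper ideal it equals $A_{X,B}(v)/v(\fa)$ for some divisorial valuation $v$. If $\fa$ is $\fm_x$-primary, this $v$ has center $x$.
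\item For an $\fm_x$-primary ideal $\fa$, we write $\ell(\fa)$ for its colength and $e(\fa)$ for its multiplicity. The \emph{local volume} is
\[
\nvol(x,X,B):=\inf_{\fa}\ \lct_x(\fa)^n\,e(\fa).
\]
For algebraic germs this agrees with the definition of \cite{Li18}, by \cite{Liu18}.
\end{enumerate}
\end{definition}

Note that the function $\ell_\Sigma$ of Definition \ref{d-nu} is non-decreasing.

\begin{lemma}\label{l-basic}
Let $(X,B)$ be a klt pair of dimension $n$ and $\Sigma\subset X$ a non-empty compact set.
\begin{enumerate}
\item $\nvol(x,X,B)\geq\nu(X,B;\Sigma)$ for every $x\in\Sigma$.
\item If $X$ is smooth and $B=bS$, where $S$ is a smooth divisor and $0\leq b<1$, then $\nu(X,B;\Sigma)\geq(1-b)^nn^n$. In particular $\nu(X,0;\Sigma)\geq n^n$ on a manifold.
\item $\nu(X,B;\Sigma)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the definition of $\nu$ to the powers $\fa^j$. We have $\lct_x(\fa^j)=\lct_x(\fa)/j$ and $n!\,\ell(\fa^j)/j^n\to e(\fa)$.

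(2) At a smooth point without boundary, $n!\,\ell(\fa)\lct_x(\fa)^n\geq n^n$ by \cite{dFEM04}. This gives the case $b=0$. Since $(X,S)$ is log canonical, $A_{X,bS}\geq(1-b)A_{X,0}$, and the general case follows.

(3) By compactness we may work on a small open set $U\subset X$ with a finite morphism $\pi$ onto an open subset of $\C^n$. Let $D$ be the sum of $B$ and the ramification divisor of $\pi$. It is effective and $\Q$-Cartier. After shrinking $U$, the pair $(U,B+\eta D)$ is klt for some $\eta>0$. A divisorial valuation $v$ centered at $x\in U$ restricts to one on $\C^n$ with log discrepancy
\[
A_{X,B}(v)+v(D)\leq(1+\eta^{-1})A_{X,B}(v).
\]
So if $\lct_x(\fa)\leq1/t$, the ideal $\fa\cap\OO_{\C^n,\pi(x)}$ has threshold at most $(1+\eta^{-1})/t$. Its colength is at most $\ell(\fa)$, and we conclude by the inequality used in (2).
\end{proof}

\subsection{Known results}

The first result is the Koll\'ar--Shokurov connectedness theorem. Its proof, and that of inversion of adjunction \cite[Theorem 5.50]{KM98}, rests on relative Kawamata--Viehweg vanishing, which holds for analytic spaces by \cite[Theorem 3.7]{Nak87}.

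\begin{theorem}[{\cite[Theorem 5.48]{KM98}}]\label{t-conn}
Let $g:Y\to X$ be a projective resolution of a normal variety. Let $D$ be a $\Q$-divisor on $Y$ with simple normal crossing support such that $g_*D\geq0$ and $-(K_Y+D)$ is $g$-nef. Then the union of the components of $D$ with coefficient at least $1$ meets each fiber of $g$ in a connected set.
\end{theorem}

Next is effective base point freeness, in the case we need.

\begin{theorem}[{\cite{Kol93}, \cite[Theorem 6.4]{Fuj22}}]\label{t-bpf}
For every $n$ there is a positive integer $a_n$ with the following property. Let $(X,B)$ be a klt pair of dimension $n$ and $f:X\to Z$ a projective morphism. If $\OO_X(-r(K_X+B))$ is an $f$-ample line bundle for a positive integer $r$, then $\OO_X(-a_nr(K_X+B))$ is $f$-generated.
\end{theorem}

\begin{theorem}[{\cite{XZ24,XZ25}}]\label{t-XZ}
Fix $n$, $q$ and $\epsilon>0$. The $n$-dimensional algebraic klt germs $x\in(X,B)$ such that $qB$ is integral and $\nvol(x,X,B)\geq\epsilon$ have bounded embedding dimension.
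\end{theorem}

Indeed, by \cite{XZ25} such a germ degenerates to a K-semistable log Fano cone with the same local volume. These cones form a bounded family by \cite{XZ24}, and the embedding dimension does not drop under the degeneration.

\begin{lemma}\label{l-mult}
A rational singularity of dimension $d$ and embedding dimension $e$ has multiplicity at most $(e+1)^d$.
\end{lemma}

\begin{proof}
We may assume $d\geq 1$. Let $\fq$ be a reduction of $\fm$ generated by $d$ elements. The local ring is Cohen--Macaulay, so its multiplicity is $\ell(\fq)$. By the Brian\c{c}on--Skoda theorem of \cite{LT81}, $\fm^d\subset\fq$. Hence $\ell(\fq)\leq\ell(\fm^d)\leq(e+1)^d$.
\end{proof}

\subsection{Technical lemmas}

The first lemma is a weak form of the summation formula of Musta\c{t}\u{a} and Takagi \cite{Mus02,Tak06}. We include a proof that is valid for analytic germs.

\begin{lemma}\label{l-sum}
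Let $x\in(X,B)$ be a klt germ, $\fa_1,\dots,\fa_r$ non-zero ideals and $c\in\Q_{>0}$. If $(\fa_1+\dots+\fa_r)^c$ is klt at $x$, then there are rational numbers $c_i\geq0$ with $\sum c_i=c$ such that $\prod\fa_i^{c_i}$ is klt at $x$.
\end{lemma}

\begin{proof}
By induction it suffices to prove the following. If $\mathfrak d$ is a product of ideals with non-negative rational exponents and $\mathfrak d\cdot(\fa+\fb)^c$ is klt at $x$, then $\mathfrak d\cdot\fa^s\fb^{c-s}$ is klt at $x$ for some rational $s\in[0,c]$.

Let $g:Y\to X$ be a log resolution of all the data. Let $F,G,H,D$ be the divisors defined on $Y$ by $\fa$, $\fb$, $\fa+\fb$, $\mathfrak d$, and write $K_Y+B_Y=g^*(K_X+B)$. After shrinking $X$, every component of these divisors meets $g^{-1}(x)$. The effective divisors $F-H$ and $G-H$ have disjoint supports, because their ideals add up to $\OO_Y$. Put
\[
D_s:=(B_Y+D+cH)+s(F-H)+(c-s)(G-H).
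\]
By assumption, all the coefficients of $B_Y+D+cH$ are less than $1$. For $s\in[0,c]$ we have $g_*D_s\geq0$, and $-(K_Y+D_s)\equiv_g-D-sF-(c-s)G$ is $g$-nef.

Let $s_1$ be the least $s$ for which some component of $F-H$ has coefficient at least $1$ in $D_s$, with $s_1=\infty$ if $F=H$. Let $s_2$ be the greatest $s$ for which the same holds for some component of $G-H$, with $s_2=-\infty$ if $G=H$. Then $s_1>0$ and $s_2<c$. If $s_1\leq s_2$, then $D_{s_1}$ contradicts Theorem \ref{t-conn}. Hence there is a rational $s\in[0,c]$ with $s_2<s<s_1$, and all the coefficients of $D_s$ are less than $1$.
\end{proof}

\begin{corollary}\label{c-sum}
Let $x\in(X,B)$ be a klt germ of dimension $n$.
\begin{enumerate}
\item $\lct_x(\fa+\fb)\leq\lct_x(\fa)+\lct_x(\fb)$ for non-zero proper ideals $\fa,\fb$.
\item $\lct_x(\fm_x)\leq n$.
\item Let $v_1,v_2$ be divisorial valuations with center $x$, and let $h_1,\dots,h_r\in\fm_x$ be non-zero functions that generate an $\fm_x$-primary ideal. Then there is a divisorial valuation $v$ with center $x$ such that
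\[
A_{X,B}(v)\leq A_{X,B}(v_1)+A_{X,B}(v_2),\qquad v(h_i)\geq v_1(h_i)+v_2(h_i)\ \text{ for all }i.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is immediate from Lemma \ref{l-sum}. For (2), the ideal $\fm_x$ is integral over an ideal generated by $n$ functions, and a proper principal ideal has threshold at most $1$.

(3) Let $b_i=v_1(h_i)+v_2(h_i)>0$. Choose $b>0$ such that every $b/b_i$ is an integer, and let $\fb$ be the ideal generated by the $h_i^{b/b_i}$. Suppose that $\fb^c$ is klt at $x$. By Lemma \ref{l-sum} we can write $c=\sum c_i$ so that
\[
\sum_i c_i\frac{b}{b_i}\,v_j(h_i)<A_{X,B}(v_j)\qquad(j=1,2).
\]
Adding the two inequalities gives $cb<A_{X,B}(v_1)+A_{X,B}(v_2)$. Therefore $b\cdot\lct_x(\fb)\leq A_{X,B}(v_1)+A_{X,B}(v_2)$. Now take a valuation $v$ that computes $\lct_x(\fb)$, scaled so that $v(\fb)=b$.
\end{proof}

\begin{lemma}\label{l-jets}
Let $f:X\to Z$ be a proper morphism, $M$ an $f$-ample and $f$-generated line bundle, and $T\subset Z$ a compact set. There is an integer $j_0$ such that for all $z\in T$, $x\in f^{-1}(z)$ and $j>j_0$, the map
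\[
(f_*M^{j})_z\longrightarrow M^{j}\otimes\OO_{X,x}/\fm_x^{\,j-j_0}
\]
is surjective.
\end{lemma}

\begin{proof}
We may cover $T$ by finitely many small compact sets, so we may assume that $M$ is generated by finitely many global sections. They define a morphism $\varphi:X\to Z\times\PP^r$ with $M=\varphi^*\OO(1)$. It is finite because $M$ is $f$-ample. Let $\mathcal G=\varphi_*\OO_X$, and choose $j_0$ such that $\mathcal G(j_0)$ is generated over a neighborhood of $T$.

Let $y=\varphi(x)$ and $s=j-j_0$. Forms of degree $s$ with coefficients in $\OO_{Z,z}$ surject onto $\OO(s)\otimes\OO_y/\fm_y^s$. Multiplying them by generators of $\mathcal G(j_0)$, we see that $(f_*M^j)_z$ surjects onto $\mathcal G(j)_y/\fm_y^s\mathcal G(j)_y$. Finally, $\OO_{X,x}$ is a direct factor of $\mathcal G_y$ and $\fm_y\OO_{X,x}\subset\fm_x$.
\end{proof}

\section{Local volumes over a Fano contraction}

In this section we prove Theorem \ref{t-key}. We first explain the idea. An ideal on $X'$ with small threshold is detected by a valuation $v$. Anticanonical sections on $X$ give functions on $X'$, but their order along $v$ is shifted, in proportion to their degree and to the increase in the log discrepancy of $v$. This increase is at most the log discrepancy of $v$ on $X'$. We can therefore use sections whose degree is comparable to the inverse of the threshold. These sections generate so many jets on $X$ that the ideal must have large colength.

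\begin{proof}[Proof of Theorem \ref{t-key}]
Let $M=\OO_X(-m(K_X+B))$, $\Sigma=f^{-1}(T)$ and $\Sigma'=f'^{-1}(T)$. Let $j_0$ be given by Lemma \ref{l-jets}. Choose a positive integer $r$ such that $rm(K_{X'}+B')$ is Cartier near $\Sigma'$. For $t\gg0$, let $j=j(t)$ be the largest multiple of $r$ with $jm\leq t$, and define $\tau(t)$ by
\[
\frac1{\tau(t)}=\frac1t+\frac n{j-j_0}.
\]
Since $j=t/m+O(1)$, we have $\tau(t)/t\to1/(mn+1)$. Thus it is enough to show that
\begin{equation}\label{e-goal}
\ell_{\Sigma'}(t)\geq\ell_\Sigma(\tau(t))\qquad\text{for all }t\gg0.
\end{equation}

Let $x'\in\Sigma'$, let $z=f'(x')$, and let $\fa$ be an $\fm_{x'}$-primary ideal with $\lct_{x'}(\fa)\leq1/t$. Choose a divisorial valuation $v=c\cdot\operatorname{ord}_P$ with center $x'$ such that
\[
A_{X',B'}(v)=1,\qquad v(\fa)\geq t.
\]
We may assume that $P$ is a divisor on $Y$. Its image $p(P)$ is contained in $f^{-1}(z)$. Put
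\[
E=p^*(K_X+B)-p'^*(K_{X'}+B')\geq0,\qquad a=A_{X,B}(v)=1-v(E).
\]
Then $0<a\leq1$. Let $R=(f_*M^j)_z$, and let $R^{\geq at}\subset R$ be the subspace of sections $\sigma$ with $v(\sigma)\geq at$.

\begin{claim}\label{cl-upper}
$\ell(\fa)\geq\dim R/R^{\geq at}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl-upper}]
Let $M'=\OO_{X'}(-jm(K_{X'}+B'))$. Over a neighborhood of $z$ we have
\[
p^*M^j=p'^*M'\otimes\OO_Y(-jmE)\subset p'^*M'.
\]
So each $\sigma\in R$ defines a section of $M'$ near $f'^{-1}(z)$. After trivializing $M'$ at $x'$, we obtain a function $h_\sigma\in\OO_{X',x'}$. It depends linearly on $\sigma$ and satisfies
\[
v(h_\sigma)=v(\sigma)+jm(1-a).
\]
If $h_\sigma\in\fa$, then $v(\sigma)\geq t-jm(1-a)\geq at$, because $jm\leq t$. Hence the kernel of the map $R\to\OO_{X',x'}/\fa$ is contained in $R^{\geq at}$.
\end{proof}

\begin{claim}\label{cl-lower}
$\dim R/R^{\geq at}\geq\ell_\Sigma(\tau(t))$.
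\end{claim}

\begin{proof}[Proof of Claim \ref{cl-lower}]
Choose a point $x\in p(P)\subset\Sigma$. Let $I\subset\OO_{X,x}$ be the stalk of $p_*\OO_Y(-\lceil at/c\rceil P)$. It is a non-zero proper ideal, and
\[
\lct_x(I)\leq\frac{A_{X,B}(v)}{at}=\frac1t.
\]
The ideal $\fb=I+\fm_x^{\,j-j_0}$ is $\fm_x$-primary. By Corollary \ref{c-sum}(1) and (2), $\lct_x(\fb)\leq1/\tau(t)$, and so $\ell(\fb)\geq\ell_\Sigma(\tau(t))$. By Lemma \ref{l-jets}, the map $R\to M^j\otimes\OO_{X,x}/\fb$ is surjective. It vanishes on $R^{\geq at}$, which proves the claim.
\end{proof}

The integers $j_0$ and $r$ do not depend on $x'$ or $\fa$. So the two claims give \eqref{e-goal}.
\end{proof}

\begin{remark}\label{r-sharp}
A loss of the size allowed by Theorem \ref{t-key} does occur, up to an exponential factor. Let $n\geq3$, let $Z\subset\PP^{n+1}$ be the cone over a smooth hypersurface of degree $n-1$, and let $f:X\to Z$ be the blow-up of the vertex $z$, with exceptional divisor $E$. Then $K_X=f^*K_Z+E$, so the theorem applies with $X'=Z$ and $m=1$. It says that $\nu$ drops by a factor of at most $(n+1)^n$. On the other hand $\lct_z(\fm_z)=2$ and $e(\fm_z)=n-1$. By Lemma \ref{l-basic}, $\nu$ drops by a factor of at least $(n/2)^n/(n-1)$.
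\end{remark}

\section{Finite covers of analytic germs}

In this section we prove Theorem \ref{t-cover}. Let $B_W$ be the pullback of $B$, and write $S=\OO_{W,w}$ and $R=S^G=\OO_{X,x}$. By \cite[Proposition 5.20]{KM98}, the pair $(W,B_W)$ is klt and $\lct_x(\fa)=\lct_w(\fa S)$ for every $\fm_x$-primary ideal $\fa$. We abbreviate $A_{W,B_W}$ to $A$.

We begin with a filtration of $S$ that is as small as the adic filtration of a smooth point. As in \cite{BL21}, it is obtained as a flat limit.

\begin{lemma}\label{l-flat}
There are $\fm_w$-primary ideals $\fq_1\supset\fq_2\supset\cdots$ such that
\[
\fq_i\fq_j\subset\fq_{i+j},\qquad\ell(\fq_j)=\binom{j+n-1}{n},\qquad\lct_w(\fq_j)\leq\frac nj.
\]
\end{lemma}

\begin{proof}
Choose a holomorphic arc $\gamma:(\C,0)\to(W,w)$ such that, for $s\neq0$, the point $\gamma(s)$ is a smooth point of $W$ outside $\Supp B_W$. Let $\Gamma\subset W\times\C$ be its graph and $\mathfrak p\subset\OO:=\OO_{W\times\C,(w,0)}$ the ideal of $\Gamma$. Let $\fq_j$ be the image in $S=\OO/(s)$ of the symbolic power $\mathfrak p^{(j)}$. The first property is clear.

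The $\C\{s\}$-module $\OO/\mathfrak p^{(j)}$ is finite and torsion free, hence free. Its rank is $\binom{j+n-1}{n}$, because $\OO_{\mathfrak p}$ is regular of dimension $n$. This gives the colength.

Suppose that $\fq_j^c$ is klt at $w$. By inversion of adjunction, $(\mathfrak p^{(j)})^c$ is klt near $(w,0)$ on $(W\times\C,B_W\times\C)$. Blowing up $\Gamma$ at its general point, we find $cj<n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cover}]
Fix a large integer $k$. Choose $N$ with $\fm_w^N\subset\fq_k$, and let $V=S/\fm_w^N$. The group $G$ acts on $V$.

\smallskip
\noindent\emph{Step 1: The space of filtrations.}
A filtration of $V$ is a function $\lambda:V\setminus\{0\}\to\R$ for which there is a basis $e_1,\dots,e_d$ with
\[
\lambda\Bigl(\sum c_ie_i\Bigr)=\min\{\lambda(e_i):c_i\neq0\}.
\]
We call such a basis adapted to $\lambda$. Any two filtrations $\lambda,\lambda'$ have a common adapted basis, and we set
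\[
d(\lambda,\lambda')^2=\sum_i\bigl(\lambda(e_i)-\lambda'(e_i)\bigr)^2.
\]
With this distance, the space of filtrations is the product of a line with the Euclidean cone over the Tits building of $V$. It is a complete CAT(0) space \cite[Chapters II.3 and II.10]{BH99}. The midpoint of $\lambda$ and $\lambda'$ has the same adapted basis, with the averaged values. Note that $|\lambda-\lambda'|\leq d(\lambda,\lambda')$ pointwise.

If $\lambda$ takes values in $[0,k]$, we regard it as a function on $S$, equal to $k$ on $\fm_w^N$. Let $\mathcal K$ be the set of filtrations with values in $[0,k]$ that satisfy the following two conditions.
\begin{enumerate}[label=(\alph*)]
\item In an adapted basis, $\sum_i(k-\lambda(e_i))=\binom{k+n}{n+1}$.
\item For every $\eta>0$ there is a divisorial valuation $v$ with center $w$ such that $A(v)\leq n$ and $v\geq\lambda-\eta$ on $S$.
\end{enumerate}
The set $\mathcal K$ is closed and $G$-stable.

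\smallskip
\noindent\emph{Step 2: $\mathcal K$ is non-empty.}
Let $\lambda_0(h)=\max\{j\leq k:h\in\fq_j\}$, where $\fq_0=S$. Condition (a) holds because
\[
\sum_i(k-\lambda_0(e_i))=\sum_{j=1}^k\ell(\fq_j)=\binom{k+n}{n+1}.
\]
Let $v$ compute $\lct_w(\fq_{k!})$, scaled so that $v(\fq_{k!})=k!$. Then $A(v)\leq n$. For $1\leq j\leq k$, the inclusion $\fq_j^{k!/j}\subset\fq_{k!}$ gives $v(\fq_j)\geq j$. Thus $v\geq\lambda_0$, and (b) holds.

\smallskip
\noindent\emph{Step 3: $\mathcal K$ is convex.}
Let $\lambda$ be the midpoint of $\lambda_1,\lambda_2\in\mathcal K$. Condition (a) is clear. Given $\eta$, let $v_1,v_2$ be valuations as in (b) for $\lambda_1,\lambda_2$. Lift a common adapted basis to elements $h_1,\dots,h_d\in S$, and let $h_{d+1},\dots,h_r$ generate $\fm_w^N$. Apply Corollary \ref{c-sum}(3) to $v_1/2$, $v_2/2$ and the non-units among the $h_i$. We obtain a valuation $v$ with center $w$ such that $A(v)\leq n$ and
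\[
v(h_i)\geq\tfrac12\bigl(v_1(h_i)+v_2(h_i)\bigr)\geq\lambda(h_i)-\eta\qquad\text{for all }i.
\]
Here the first inequality is trivial for units. Every element of $S$ is a $\C$-linear combination of $h_1,\dots,h_d$ plus an element of $\fm_w^N$. Hence $v\geq\lambda-\eta$ on $S$, and $\lambda\in\mathcal K$.

By the Bruhat--Tits fixed point theorem \cite[Corollary II.2.8]{BH99}, there is a $G$-invariant filtration $\lambda\in\mathcal K$. We fix it, together with a valuation $v$ as in (b) for $\eta=1$.

\smallskip
\noindent\emph{Step 4: Descent to $X$.}
For $0<y\leq k$, let $S_y=\{h\in S:\lambda(h)\geq y\}$. This is a $G$-stable subspace, and condition (a) says that
\begin{equation}\label{e-int}
\int_0^k\dim(S/S_y)\,dy=\binom{k+n}{n+1}.
\end{equation}
Independently of $k$, choose $b_1,\dots,b_{|G|}\in S$ that form a basis of $\operatorname{Frac}S$ over $\operatorname{Frac}R$. Let $\theta=\det(g(b_i))_{g,i}$, which is non-zero. Since $A(v)\leq n$, we have $v(\theta)\leq n/\lct_w(\theta)$, where the right side is $0$ if $\theta$ is a unit. Put $C=1+n/\lct_w(\theta)$. This constant does not depend on $k$.

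For $C<y\leq k$, consider the $\fm_x$-primary ideal
\[
\fa_y=\{a\in R:v(a)\geq y-C\}.
\]
It satisfies $\lct_x(\fa_y)=\lct_w(\fa_yS)\leq n/(y-C)$. Suppose that $h=\sum a_ib_i\in S_y$ with $a_i\in R$. Then $g(h)=\sum a_ig(b_i)$ lies in $S_y$ for every $g\in G$, so $v(g(h))\geq y-1$. By Cramer's rule $v(\theta a_i)\geq y-1$, and therefore $a_i\in\fa_y$.

In other words, the kernel of the linear map $R^{\oplus|G|}\to S/S_y$ given by the $b_i$ is contained in $\fa_y^{\oplus|G|}$. It follows that
\[
\dim(S/S_y)\geq|G|\cdot\ell(\fa_y)\geq|G|\cdot\ell_{\{x\}}\Bigl(\frac{y-C}{n}\Bigr).
\]
Let $\nu'<\nu(X,B;\{x\})$. Integrating, and using \eqref{e-int}, we obtain
\[
\binom{k+n}{n+1}\geq\frac{|G|\,\nu'}{n^n}\cdot\frac{k^{n+1}}{(n+1)!}-O(k^n).
\]
Letting $k\to\infty$ gives $|G|\,\nu'\leq n^n$, which proves the theorem.
\end{proof}

\begin{corollary}\label{c-index}
Let $(X,B)$ be a klt pair of dimension $n$ and $\Sigma\subset X$ a compact set. At each point of $\Sigma$, every $\Q$-Cartier divisorial sheaf has index at most $n^n/\nu(X,B;\Sigma)$.
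\end{corollary}

\begin{proof}
A divisorial sheaf of index $r$ at $x$ defines a cyclic cover of degree $r$ of the germ $(X,x)$. The cover is normal, \'etale in codimension one, and has a single point over $x$; see \cite[Definition 5.19]{KM98}. Apply Theorem \ref{t-cover}, noting that $\nu(X,B;\{x\})\geq\nu(X,B;\Sigma)$.
\end{proof}

\section{The target of a Fano contraction}

The target $Z$ may have smaller dimension than $X$, and $K_Z$ need not be $\Q$-Cartier. So Theorem \ref{t-key} does not apply to $Z$ directly. We apply it to the relative anticanonical cone, which contains $Z$.

\begin{proposition}\label{p-alg}
For every $n$ there is an integer $e_n$ with the following property. Let $f:X\to Z$ be a projective contraction of algebraic varieties such that $X$ is smooth of dimension $n$ and $-K_X$ is $f$-ample. Then $\edim_zZ\leq e_n$ for every $z\in Z$.
\end{proposition}

\begin{proof}
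Let $m=a_n$ and $M=\OO_X(-mK_X)$. By Theorem \ref{t-bpf}, $M$ is $f$-generated. Consider
\[
\pi:Y=\Spec_X\bigoplus_{j\geq0}M^j\to X,\qquad g:Y\to C=\Spec_Z\bigoplus_{j\geq0}f_*M^j.
\]
The variety $Y$ is smooth of dimension $n+1$, and $C$ is normal. The morphism $g$ is proper and birational. It maps the zero section $X_0\cong X$ onto the closed subvariety $Z\subset C$ by $f$, and it is an isomorphism outside $X_0$. In particular $\pi^*M$ is $g$-ample and $g$-generated.

We have $K_Y\sim\pi^*(K_X+M)$ and $X_0\sim-\pi^*M$. Put
\[
B_1=\Bigl(1-\frac1m\Bigr)X_0,\qquad B_2=\Bigl(1-\frac1{2m}\Bigr)X_0.
\]
Then
\[
m(K_Y+B_1)\sim0,\qquad-2m(K_Y+B_2)\sim\pi^*M.
\]
Let $\Delta=g_*B_1$. The first relation shows that $K_Y+B_1=g^*(K_C+\Delta)$. Hence $(C,\Delta)$ is klt and $K_Y+B_2\geq g^*(K_C+\Delta)$.

By the second relation, Theorem \ref{t-key} applies to $(Y,B_2)$ and $(C,\Delta)$ over $C$, with $2m$ in place of $m$. Together with Lemma \ref{l-basic}, it gives
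\[
\nvol(z,C,\Delta)\geq\Bigl(\frac{n+1}{2m\,(2m(n+1)+1)}\Bigr)^{n+1}.
\]
This bound depends only on $n$, and $m\Delta$ is integral. By Theorem \ref{t-XZ}, $\edim_zC$ is bounded in terms of $n$. Since $\edim_zZ\leq\edim_zC$, we are done.
\end{proof}

\begin{theorem}\label{t-target}
Let $f:X\to Z$ be a contraction from a complex manifold of dimension $n$ such that $-K_X$ is $f$-ample. Then $\edim_zZ\leq e_n$ for every $z\in Z$.
\end{theorem}

\begin{proof}
Let $e=\edim_zZ$. After shrinking $Z$, there are closed embeddings $Z\subset U$ and $X\subset U\times\PP^r$, where $U\subset\C^e$ is a neighborhood of $z=0$. Let $\mathfrak n$ be the maximal ideal of $\OO_{U,0}=\C\{z_1,\dots,z_e\}$. Let $X_j\subset X$ be the projective scheme defined by $\mathfrak n^{j+1}$.

\smallskip
\noindent\emph{Step 1: The order of approximation.}
By Grauert's comparison theorem \cite[Chapter III]{BS76}, we have $\widehat\OO_{Z,z}=\varprojlim H^0(X_j,\OO)$. By Chevalley's lemma, there is a $j$ such that the kernel of $\OO_{Z,z}\to H^0(X_j,\OO)$ is contained in $\fm_z^2$. Let $Q$ be the image of this map, so that $Q$ surjects onto $\OO_{Z,z}/\fm_z^2$.

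The spaces $H^0(X_k,\OO)$ are finite dimensional. Hence their images in $H^0(X_j,\OO)$ stabilize, and the stable image is $Q$. Fix $k\geq\max\{j,1\}$ for which the image is $Q$.

\smallskip
\noindent\emph{Step 2: An algebraic contraction.}
Near $X_0$, the ideal of $X$ is generated by homogeneous polynomials $F_1,\dots,F_a$ with coefficients in $\OO_{U,0}$. Let $c=e+r-n$. Since $X$ is smooth, at each point of $X_0$ some $c$ of the $F_i$ generate this ideal. By faithful flatness, the same is true in the corresponding local ring of the scheme $\PP^r_{\OO_{U,0}}$. We therefore have finitely many identities of homogeneous polynomials
\begin{equation}\label{e-artin}
H_\alpha F_i=\sum_{l\in I_\alpha}G_{\alpha il}F_l\qquad(1\leq i\leq a),
\end{equation}
where $|I_\alpha|=c$ and the open sets $\{H_\alpha\neq0\}$ cover $X_0$. On $X_0\cap\{H_\alpha\neq0\}$, the differentials of the $F_l$ with $l\in I_\alpha$ are independent.

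The identities \eqref{e-artin} are polynomial equations in the coefficients of the $F_i$, $G_{\alpha il}$ and $H_\alpha$. By Artin approximation \cite{Art69}, they have a solution $F'_i,G'_{\alpha il},H'_\alpha$ with coefficients regular on an \'etale neighborhood $U'$ of $0\in\mathbb A^e$, congruent to the given solution modulo $\mathfrak n^{k+1}$. Let $X'\subset U'\times\PP^r$ be defined by the $F'_i$. Then $X'_k=X_k$.

At each point of $X_0$, the scheme $X'$ is defined by $c$ equations with independent differentials. So it is smooth of dimension $n$ there. Moreover
\[
\Omega_{X'}|_{X_0}\cong\Omega_{X_1}|_{X_0}\cong\Omega_X|_{X_0},
\]
so $-K_{X'}$ is ample on $X_0$. We shrink $U'$ and keep only the component of $X'$ that contains the connected set $X_0$. Then $X'$ is a smooth variety and $-K_{X'}$ is ample over $U'$. Let $X'\to Z'\to U'$ be the Stein factorization, and let $z'\in Z'$ be the image of $X_0$. By Proposition \ref{p-alg}, $\edim_{z'}Z'\leq e_n$.

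\smallskip
\noindent\emph{Step 3: Conclusion.}
Consider the homomorphism of local $\C$-algebras
\[
\OO_{Z',z'}\to H^0(X'_k,\OO)=H^0(X_k,\OO)\to Q\to\OO_{Z,z}/\fm_z^2.
\]
It sends each coordinate $z_i$ to $z_i$, so it is surjective. Hence $e\leq\edim_{z'}Z'\leq e_n$.
\end{proof}

\section{Main Theorems}

We use the following consequence of the negativity lemma: a sequence of $(K_X+B)$-flips and divisorial contractions satisfies hypothesis (ii) of Theorem \ref{t-key}; see \cite[Lemma 3.38]{KM98}.

\begin{proof}[Proof of Theorem \ref{t-one}]
The bound on the embedding dimension of $Z$ is Theorem \ref{t-target}. The variety $Z$ has rational singularities by the last lemma of \cite[Section 2]{DH20}. So the bound on the multiplicity follows from Lemma \ref{l-mult}.

For (2), we apply Theorem \ref{t-key} with $T=Z$ and $m=a_n$, as Theorem \ref{t-bpf} allows. By Lemma \ref{l-basic}(2),
\[
\nu(X',0)\geq\frac{n^n}{(mn+1)^n}.
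\]
By Lemma \ref{l-basic}(1), the local volumes of $X'$ satisfy the same bound. By Corollary \ref{c-index}, all the indices are at most $(mn+1)^n$.

Suppose finally that $X$ and $Z$ are projective. Choose an ample divisor $H$ on $Z$ such that $L=-K_X+f^*H$ is ample. By \cite{AS95}, $K_X+(m+1)L$ is base point free for $m=n(n+1)/2$. Thus $-mK_X$ is $f$-generated, and we may use this value of $m$ above. For $n\geq2$ it satisfies $mn+1\leq n^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-many}]
Set $(X_0,B_0)=(X,B)$ and $\delta_0=\epsilon$. Define recursively
\[
m_i=a_n\,q\,\lfloor n^n/\delta_i\rfloor!\,,\qquad\delta_{i+1}=\frac{\delta_i}{(m_in+1)^n}.
\]
We show by induction that $\nu(X_i,B_i)\geq\delta_i$.

Assume this for $i$, and let $f_i:X_i\to Z_i$ be the contraction of the next step. The divisor $qB_i$ is integral. By Corollary \ref{c-index}, $q\lfloor n^n/\delta_i\rfloor!\,(K_{X_i}+B_i)$ is Cartier. By Theorem \ref{t-bpf}, $-m_i(K_{X_i}+B_i)$ is $f_i$-ample and $f_i$-generated. Theorem \ref{t-key}, applied over $Z_i$, gives $\nu(X_{i+1},B_{i+1})\geq\delta_{i+1}$.

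So we may take $\delta=\delta_k$. The bound on the indices follows from Corollary \ref{c-index}. If $X_k$ is projective, its embedding dimensions are bounded by Lemma \ref{l-basic}(1) and Theorem \ref{t-XZ}. Its multiplicities are then bounded by Lemma \ref{l-mult}, since klt singularities are rational.
\end{proof}

\begin{remark}
For $n\geq3$, no bound in Theorem \ref{t-many} can depend on $n$ alone, even for manifolds. Every projective $\Q$-factorial terminal variety is the output of a relative MMP that starts from a resolution, and terminal singularities have unbounded index. This is consistent with Conjecture \ref{c-uniform}, where the bound may depend on the initial pair.
\end{remark}

\end{document}
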